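\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{ass}{Assumption}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gT}{\mathbf{T}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[A converse to Fano's lemma]{Estimation in Convex Models under an Arbitrary Norm: a Converse to Fano's Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to logarithmic factors, the minimax risk for estimating an affine parameter of a convex statistical model under an arbitrary norm. It is given by the best lower bound that Fano's lemma can produce from a local packing. A logarithmic factor is shown to be unavoidable, whilst the term that depends on the confidence level is obtained up to a numerical constant. The upper bound holds for every dominated and totally bounded convex model and is stable under misspecification. The matching lower bound uses a mild comparison between the Kullback--Leibler divergence and the Hellinger distance, which we dispense with for Hilbertian norms. Our estimator is built from Gibbs averages of tests and is analysed through Laplace transforms only. The result also covers Gaussian linear inverse problems with an arbitrary compact convex constraint.
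\end{abstract}

\maketitle

\section{Introduction}
This paper addresses the following question. We observe an $n$-sample from $P_\theta$, where $\theta$ lies in a convex set $\Theta$ and $\theta\mapsto P_\theta$ is affine, and we measure the error with a seminorm $\norm{\cdot}$. Is the minimax risk determined by the geometry of $\Theta$? This framework includes density estimation under convex smoothness or shape constraints, mixtures, deconvolution and censoring. The loss may be an $\mathbb L_p$-norm, a Sobolev norm, the Wasserstein distance $W_1$ or any other integral probability metric.

Lower bounds are usually obtained as follows. One exhibits $N$ parameters that are $r$-separated for the loss and whose distributions lie in a Hellinger ball of squared radius about $(\log N)/n$, and one applies Fano's lemma. Let $\ff(n)$ be the largest separation that can be achieved in this way. The matching upper bound is then sought case by case. We show that, up to logarithmic factors, it always exists.

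Let us explain the difficulty. A single linear form $f(\theta)$ of norm at most one can be estimated, with probability $1-e^{-\xi}$, with an error of order $\omega(\xi/n)$, where
\[
\omega(x)=\sup\{\norm{\theta-\theta'}:\ h^2(P_\theta,P_{\theta'})\le x\}
\]
and $h$ is the Hellinger distance. If $\Theta$ is covered by $e^H$ balls of radius $\varepsilon$, a union bound gives an error of order $\varepsilon+\omega(H/n)$ for $\theta$. This may be wrong by a power of $n$. For densities on $[0,1]^D$ with values in $[1/2,2]$, $D\ge3$, and the loss $W_1$, it gives $n^{-1/(D+2)}$ instead of $n^{-1/D}$.

Now suppose that we knew a Hellinger ball of squared radius $H/n$ containing $\theta$. By the definition of $\ff$, it can be covered by $e^{H/2}$ balls of radius about $\ff(n)$. The entropy would thus be halved at the cost of an error $\ff(n)$, and $\log H$ such steps would solve the problem. However, such a Hellinger ball cannot be found in general. In the example above there is not even a uniformly consistent estimator in Hellinger distance.

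Our main observation is that the ball need not be found. We write each linear form as the sum of two terms. The first is a mixture of forms that is dominated by $e^{H}$ times a common prior. The second is controlled by two one-sided tests. For any given centre of the ball these tests can be chosen so that their confidence bounds are close to each other. If we only require them to be close \emph{on average under a Gibbs measure} on the forms, the minimax theorem removes the dependence on the centre.

\subsection{Entropy versus modulus of continuity}
Our question has been answered in two extreme situations.

The first is that of a loss which is equivalent to the Hellinger distance. The risk is then governed by metric entropy, as shown by Le Cam (1973), Birg\'e (1983) and Yang and Barron (1999). Characterisations up to constants were obtained by Neykov (2023) for a directly observed Gaussian mean in a convex set under the Euclidean loss, and by Shrotriya and Neykov (2022) for bounded convex classes of densities under the $\mathbb L_2$-loss. For mixtures we refer to Jia et al.\ (2023), Compton et al.\ (2026) and Chen and Wu (2026). In their own settings these results are sharper than ours. They do not carry over to other losses. Even for Gaussian mixtures, the total variation and Hellinger distances are not equivalent (Jung and Gao, 2026).

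The second is that of a real-valued linear functional. The risk is then governed by $\omega$, so that two points suffice for the lower bound. This is due to Donoho and Liu (1991), Donoho (1994), Juditsky and Nemirovski (2009) and Polyanskiy and Wu (2019).

Between these extremes less is known. Juditsky and Nemirovski (2020) obtain nearly optimal estimators in Gaussian inverse problems for specific families of symmetric sets and norms. Baraud (2021) builds tests adapted to several losses and bounds the risk by the supremum of an empirical process. Chen et al.\ (2024) treat general convex models, in a wider interactive framework, with upper and lower bounds that are only polynomially related. To our knowledge, no characterisation of the exponent of the minimax rate was available for a general convex model and a general norm.

\subsection{Gibbs measures and tests}
We start from an idea of Baraud and Romon (2026). They replace the supremum of a family of test statistics by an average under a Gibbs measure. Complexity is then measured by a prior, and only the Laplace transform of the tests at fixed parameters has to be controlled. They apply it, in the line of Catoni (2004), to Hellinger-type losses. We need both features of this approach. Our tests and our priors depend on past observations, and it is the mass of these priors, rather than the size of their supports, that we control.

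We also borrow from other sources. Obtaining tests from a minimax theorem goes back to Le Cam and Birg\'e and is central in Juditsky and Nemirovski (2009). Solving a new saddle-point problem at each step of an exponential weighting scheme is the principle of exploration by optimisation (Lattimore and Szepesv\'ari, 2020) and is close to defensive forecasting (Vovk et al., 2005). Chaining with priors appears in Audibert and Bousquet (2007).

\subsection{What does this paper add?}
For every integer $S\ge1$ we build an estimator which satisfies, with probability at least $1-e^{-\xi}$,
\begin{equation}\label{eq-intro}
\norm{\widehat\theta-\theta}\le C\Big[\varepsilon+S\,\ff\Big(\frac{n}{SH^{1/S}}\Big)+\omega\Big(\frac{\xi}{n}\Big)\Big].
\end{equation}
With $S$ of order $\log H$, the middle term is at most $C(\log H)^2\ff(n)$. The global entropy therefore only enters through its logarithm, that is, through the iterated logarithm of a covering number. The characterisation of the minimax risk follows (Corollary~\ref{cor-main}).

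No such result can hold up to constants. We exhibit a model in which the risk exceeds $\ff(n)$ by a factor of order $\log H$ and in which \eqref{eq-intro} is of the right order for all $S$ up to $\log H/\log\log H$. We do not know whether the largest possible ratio between the risk and $\ff(n)$ is closer to $\log H$ or to $(\log H)^2$. We make no claim about computational efficiency.

\subsection{Outline and notation}
Section~\ref{s-set} describes the framework and Section~\ref{s-comp} the measures of complexity, together with the lower bound. The estimator and the main theorem are given in Section~\ref{s-est}, and their consequences in Section~\ref{s-mini}. Section~\ref{s-pf1} proves the main theorem and Section~\ref{s-pf2} everything else.

We write $Pu=\int u\,dP$, $h^2(P,Q)=\frac12\int(\sqrt{dP}-\sqrt{dQ})^2$, and $\KL$ for the Kullback--Leibler divergence. The Euclidean norm is $|\cdot|$. Points are $r$-separated if their mutual distances for $\norm{\cdot}$ are at least $r$. The letters $c,C$ stand for positive numerical constants.

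\section{The statistical setting}\label{s-set}
Let $\Theta$ be a convex subset of a real vector space with a seminorm $\norm{\cdot}$. We assume that $\Theta$ is totally bounded and, to avoid trivialities, that its diameter is positive. By a \emph{ball} we mean a closed $\norm{\cdot}$-ball centred in $\Theta$. The probabilities $P_\theta$ on the measurable space $\cX$ are dominated by a probability $\mu$, and $\theta\mapsto P_\theta$ is affine. We write $h(\theta,\theta')$ for $h(P_\theta,P_{\theta'})$. No relation between $h$ and $\norm{\cdot}$ is assumed. Since $\norm{\cdot}$ is a seminorm, nuisance parameters are allowed.

Estimators take their values in $\Theta$ and may be randomised. The minimax risk at level $e^{-\xi}$ is
\[
R_n(\xi)=\inf\Big\{r>0:\ \exists\,\widehat\theta,\ \sup_{\theta\in\Theta}P_\theta^{\otimes n}\big[\norm{\widehat\theta-\theta}>r\big]\le e^{-\xi}\Big\}.
\]
For our main upper bounds the model need not be exact. The data $X_1,\dots,X_n$ are independent with arbitrary distributions $P_1^\star,\dots,P_n^\star$, and we set
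\[
\Delta(\theta)=\sum_{i=1}^nh^2(P_i^\star,P_\theta).
\]

\section{The local complexity of the model}\label{s-comp}
\subsection{Definition}
For $\theta_0\in\Theta$ and $x>0$, let $\sB(\theta_0,x)=\{\theta\in\Theta:\ h^2(\theta,\theta_0)\le x\}$. The function $h^2$ is convex in each argument. Hence this set is convex and
\begin{equation}\label{eq-shrink}
h^2\big(\theta_0+s(\theta-\theta_0),\theta_0\big)\le s\,h^2(\theta,\theta_0)\quad\text{for }s\in[0,1].
\end{equation}
For a real number $t>0$, the \emph{Fano modulus} $\ff(t)$ is the supremum of those $r$ for which, for some $N\ge2$ and $\theta_0\in\Theta$, the set $\sB(\theta_0,(\log N)/t)$ contains $N$ points that are $r$-separated. The \emph{local entropy number} $\ee(x,N)$ is the infimum of those $r$ for which each set $\sB(\theta_0,x)$ can be covered by $N$ balls of radius $r$. Note that $\sB(\theta_0,1)=\Theta$.

The function $\ff$ is nonincreasing, and \eqref{eq-shrink} shows that
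\begin{equation}\label{eq-scale}
\ff(t/m)\le m\,\ff(t)\quad\text{and}\quad\omega(mx)\le m\,\omega(x)\quad\text{for }m\ge1.
\end{equation}
Since a maximal separated set is a covering, we also have
\begin{equation}\label{eq-ef}
\ee(x,N)\le\ff\Big(\frac{\log(N+1)}{x}\Big)\quad\text{and}\quad\ee(x,1)\le\omega(x)\le\ff\Big(\frac{\log2}{x}\Big).
\end{equation}

\subsection{The lower bound}
Fano's lemma involves $\KL$ rather than $h$. We link them by a classical condition, which is used for lower bounds only.

\begin{ass}\label{ass}
There exists $\kappa\ge1$ such that, for every $\theta_0\in\Theta$, some probability $Q$ satisfies $\KL(P_\theta,Q)\le\kappa h^2(\theta,\theta_0)+1/n$ for all $\theta\in\Theta$.
\end{ass}

Recall that $\KL(P,Q)\le2(2+\log\norm{dP/dQ}_\infty)h^2(P,Q)$ (Birg\'e and Massart, 1998, Lemma~5). Thus $\kappa$ is a constant when the densities are bounded away from zero and infinity. If they are only bounded from above by $B$, the choice $Q=(1-\delta)P_{\theta_0}+\delta\mu$ with $\delta=(4nB)^{-2}$ gives $\kappa=10+6\log(nB)$. The next result is standard.

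\begin{prop}\label{prop-low}
Let $2\le\xi\le n$. Then $R_n(\xi)\ge\omega(\xi/n)/20$. Under Assumption~\ref{ass}, we also have $R_n(\xi)\ge c\,\ff(\kappa n)$.
\end{prop}

\section{The estimator and its main properties}\label{s-est}
Fix $\xi>0$, an integer $S\ge1$, positive integers $N_0,\dots,N_S$ with $N_S=1$, and positive integers $n_1,\dots,n_S$ with sum at most $n$. Set
\[
x_0=1,\qquad x_k=\frac{\log N_{k-1}+\xi}{n_k}\quad(1\le k\le S),
\]
choose numbers $r_k>\ee(x_k,N_k)$ for $0\le k\le S$, and let $\overline r=\sum_{k=0}^Sr_k$.

\subsection{The tests}
Cover $\Theta$ with balls of radius $r_0$ centred at $a_1,\dots,a_{N_0}$. By the Hahn--Banach theorem there exist linear forms $f_{ij}=-f_{ji}$ with $|f_{ij}|\le\norm{\cdot}$ and $f_{ij}(a_i-a_j)=\norm{a_i-a_j}$. They make up a set $\cD$ with at most $N_0^2$ elements. The seminorm $\norm{v}_{\cD}=\max_{f\in\cD}f(v)$ satisfies
\begin{equation}\label{eq-D}
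\norm{\theta-\theta'}-4r_0\le\norm{\theta-\theta'}_{\cD}\le\norm{\theta-\theta'}\quad\text{for }\theta,\theta'\in\Theta.
\end{equation}
For a Markov kernel $M$ on $\cD$, we denote by $Mf$ the linear form $\sum_{f'}M(f,f')f'$. The following proposition provides the tests.

\begin{prop}\label{prop-test}
Let $x>0$, $N\ge1$, $r>\ee(x,N)$ and $\lambda=64r/x$. For every probability $q$ on $\cD$ there exist a probability $w$ and a Markov kernel $M$ on $\cD$, and measurable real functions $u_{f,\sigma}$ on $\cX$ with finitely many values, indexed by $f\in\cD$ and $\sigma\in\{+,-\}$, with the following properties.
\begin{enumerate}
\item[(i)] $M(f,f')\le N^2w(f')$ for all $f,f'\in\cD$.
\item[(ii)] For all $f,\sigma$, all $\theta\in\Theta$ and every probability $P$ on $\cX$, the statistic
\[
t(y,\theta,f,\sigma)=\sigma\lambda^{-1}(f-Mf)(\theta)-u_{f,\sigma}(y)
\]
satisfies $\int e^{t(y,\theta,f,\sigma)}dP(y)\le\exp[5h^2(P,P_\theta)]$.
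\item[(iii)] For every $y\in\cX$, $\sum_{f}q(f)\exp[u_{f,+}(y)+u_{f,-}(y)]\le e^{x/4}$.
\end{enumerate}
\end{prop}

Property (ii) yields an upper and a lower confidence bound for $(f-Mf)(\theta)$. Property (iii) keeps them close to each other, whatever the data. Property (i) says that the remainders $Mf$ have a small complexity with respect to the prior $w$.

\subsection{The estimator}
Let $I_1,\dots,I_S$ be consecutive blocks of indices with sizes $n_1,\dots,n_S$, and let $\pi_0$ be the uniform distribution on $\cD$. Suppose that the prior $\pi_{k-1}$ has been built from the first $k-1$ blocks. We go through the indices $i\in I_k$ in increasing order. At step $i$ we form the Gibbs measure
\begin{equation}\label{eq-q}
q_i(f)\ \propto\ \pi_{k-1}(f)\exp\Big[\sum_{j\in I_k,\,j<i}(u_{j,f,+}+u_{j,f,-})(X_j)\Big]
\end{equation}
and apply Proposition~\ref{prop-test} to $(x_k,N_k,r_k,q_i)$. This gives $w_i$, $M_i$, $u_{i,f,\sigma}$ and $t_i$. At the end of the block we set
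\[
\pi_k=\frac1{n_k}\sum_{i\in I_k}w_i.
\]
By induction, $q_i$ is a measurable function of $X_1,\dots,X_{i-1}$ with finitely many values. Only finitely many choices are therefore made, and no measurability issue arises.

For $\theta\in\Theta$ we define
\[
\gT_{k,\sigma}(\theta)=\log\sum_{f\in\cD}\pi_{k-1}(f)\exp\Big[\sum_{i\in I_k}t_i(X_i,\theta,f,\sigma)\Big]
\]
and
\[
\gT(\theta)=\sum_{k=1}^S\beta_k\,\frac{\gT_{k,+}(\theta)+\gT_{k,-}(\theta)}2\quad\text{with}\quad\beta_k=\frac{64r_k}{n_kx_k}.
\]
Each $\beta_k\gT_{k,\sigma}$ is $2$-Lipschitz, so $\gT$ is $2S$-Lipschitz. Our estimator $\widehat\theta$ is the first minimiser of $\gT$ on a fixed finite $\overline r/(2S)$-net of $\Theta$. It satisfies
\begin{equation}\label{eq-min}
\gT(\widehat\theta)\le\inf_\Theta\gT+\overline r.
\end{equation}

\subsection{The main result}
\begin{thm}\label{thm-main}
For every $\theta\in\Theta$ and $z>0$, with probability at least $1-e^{-z}$,
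\begin{equation}\label{eq-main}
\norm{\widehat\theta-\theta}\le\Big[401+128\,\frac{z+5\Delta(\theta)}{\xi}\Big]\,\overline r.
\end{equation}
\end{thm}

The proof is given in Section~\ref{s-pf1}. The quantity $\overline r$ is a chaining sum in which each entropy number is computed on a Hellinger ball only. The bound keeps its order under misspecification as long as $\Delta(\theta)\le\xi$, and integrating it in $z$ gives bounds in expectation.

\section{The minimax risk of a convex model}\label{s-mini}
\subsection{The converse to Fano's lemma}
\begin{thm}\label{thm-fano}
Let $\xi\ge1$ and let $S\ge1$ be an integer. Assume that $\Theta$ can be covered by at most $e^H$ balls of radius $\varepsilon$, with $H\ge1$. There exists an estimator that satisfies \eqref{eq-main} with
\[
\overline r\le C\Big[\varepsilon+S\,\ff\Big(\frac{n}{SH^{1/S}}\Big)+\omega\Big(\frac\xi n\Big)\Big].
\]
If the span of $\Theta-\Theta$ has dimension at most $d$ modulo the kernel of $\norm{\cdot}$, the same conclusion holds with $\varepsilon=0$ and $H=2d\log(ed)$.
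\end{thm}

Taking $S=\lceil\log H\rceil$ and using \eqref{eq-scale} and Proposition~\ref{prop-low}, we obtain the answer to our question.

\begin{cor}\label{cor-main}
Let $H_n\ge e$ be such that $\Theta$ can be covered by at most $e^{H_n}$ balls of radius $\ff(n)$. Under Assumption~\ref{ass}, for $2\le\xi\le n$,
\[
c\Big[\frac{\ff(n)}{\kappa}+\omega\Big(\frac\xi n\Big)\Big]\le R_n(\xi)\le C\Big[(\log H_n)^2\,\ff(n)+\omega\Big(\frac\xi n\Big)\Big].
\]
\end{cor}

Let us comment on this result.

By \eqref{eq-scale} and \eqref{eq-ef}, $\ff(n)\ge\omega(1)(\log2)/n$. If the entropy of $\Theta$ grows at most polynomially, then $\log H_n=O(\log n)$. If moreover the densities are uniformly bounded, $R_n(2)$ lies between multiples of $\ff(n)/\log n$ and $\ff(n)\log^2n$, whatever the norm.

The corollary also compares experiments. Consider two affine models on the same set $\Theta$, the second of which satisfies Assumption~\ref{ass}. If the Hellinger distances are larger in the first model, its risk is at most $C\kappa(\log H_n)^2$ times that of the second, for every seminorm.

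Convexity cannot be dropped. For the functional $\int p^2$ of a bounded density on $[0,1]$ with smoothness $s<1/4$, $\ff(n)$ is of order $n^{-1/2}$ whilst the minimax rate is polynomially slower (Bickel and Ritov, 1988). Some assumption is also needed for the lower bound. For the set of all probabilities on $\lceil e^n\rceil$ points with the Euclidean loss, $\ff(n)\ge1$ whilst $R_n(2)\le Cn^{-1/2}$.

\subsection{A logarithmic factor is necessary}
The following example is modelled on the classical gap between the bounds of Sudakov and Dudley. Let $\ell\ge1$ and $d=4+\dots+4^\ell$, and split $\{1,\dots,d\}$ into sets $A_1,\dots,A_\ell$, where $A_k$ has $4^k$ elements. On $\cX=\{1,\dots,d\}\times\{-1,1\}$, consider
\[
P_\theta(j,s)=\frac{1+s\theta_j}{2d},\qquad\Theta=\Big[-\frac12,\frac12\Big]^d,\qquad\norm{\theta}=\sum_{k=1}^\ell4^{-k}\sum_{j\in A_k}|\theta_j|.
\]
Assumption~\ref{ass} holds with $\kappa=7$.

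\begin{prop}\label{prop-ex}
The set $\Theta$ can be covered by at most $e^d$ balls of radius $2$. For $n=d/2$,
\[
R_n(2)\ge\frac{\ell}{10}\qquad\text{and}\qquad\ff(n/m)\le8+\frac12\log_2m\quad\text{for all }m\ge1.
\]
\end{prop}

With $H=d$, the ratio $R_n(2)/\ff(n)$ is thus at least $c\log H$. Furthermore, when $S\log(eS)\le\ell$, we have $\ff(n/(SH^{1/S}))\le C\ell/S$, and $\varepsilon$ and $\omega(2/n)$ are bounded. In this whole range Theorem~\ref{thm-fano} is sharp up to a constant, and the factor $S$ in front of $\ff$ cannot be replaced by $o(S)$.

\subsection{Hilbertian losses}
Let $\ff_{\KL}(t)$ be the supremum of those $r$ for which there exist $N\ge2$, $r$-separated points $\theta_1,\dots,\theta_N\in\Theta$ and a probability $Q$ such that
\[
\frac tN\sum_{i=1}^N\KL(P_{\theta_i},Q)\le\log N.
\]
With this modulus, Assumption~\ref{ass} can be removed when the loss is Hilbertian. This covers, for instance, the $\mathbb L_2$-loss for unbounded densities.

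\begin{thm}\label{thm-hilbert}
Assume that $\norm{\cdot}$ derives from a semi-inner product. Let $\varepsilon$ and $H\ge1$ be such that $\Theta$ can be covered by at most $e^H$ balls of radius $\varepsilon$, and let $S=\lceil\log_2(2H)\rceil$. Then
\[
\frac{\ff_{\KL}(n)}{64}\le\inf_{\widehat\theta}\sup_{\theta\in\Theta}\E_\theta\norm{\widehat\theta-\theta}\le C\big[\varepsilon+\sqrt S\,\ff_{\KL}(n/S)\big]\le C\big[\varepsilon+S^{3/2}\ff_{\KL}(n)\big].
\]
\end{thm}

\subsection{The case of a Gaussian inverse problem}
Let $\Theta\subset\R^d$ be compact and convex and let $A$ be a $p\times d$ matrix. We observe $Y=A\theta+W$, where $W$ is standard Gaussian in $\R^p$. Let $\ff_A$ be the supremum of those $r$ for which, for some $N\ge2$ and $\theta_0\in\Theta$, the set $\{\theta\in\Theta:\ |A(\theta-\theta_0)|^2\le\log N\}$ contains $N$ points that are $r$-separated.

\begin{cor}\label{cor-gauss}
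For every such $\Theta$ and $A$ and every seminorm,
\[
\frac{\ff_A}{16}\le\inf_{\widehat\theta}\sup_{\theta\in\Theta}\E_\theta\norm{\widehat\theta(Y)-\theta}\le C\log^{3/2}(ed)\,\ff_A.
\]
\end{cor}

No symmetry of $\Theta$ is required, and the factor depends neither on $A$ nor on the diameter of $\Theta$.

\section{Proof of Theorem~\ref{thm-main}}\label{s-pf1}
We shall use the following case of the minimax theorem of Fan (1953).

\begin{lem}\label{lem-fan}
Let $U$ be a compact convex subset of a Hausdorff topological vector space and $V$ a convex subset of a vector space. If $F:U\times V\to\R$ is convex and lower semicontinuous in its first argument and concave in its second, then $\min_U\sup_VF=\sup_V\min_UF$.
\end{lem}

Let $\Phi$ be the set of measurable functions from $\cX$ to $[1/2,3/2]$. It is convex and weakly compact in $\mathbb L_2(\mu)$. A convex function on $\Phi$ is weakly lower semicontinuous as soon as it is lower semicontinuous for the norm. By dominated convergence, this applies to $\varphi\mapsto Q\varphi$ and $\varphi\mapsto Q(1/\varphi)$ when $Q\ll\mu$.

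\begin{lem}\label{lem-phi}
Let $P$ and $Q$ be probabilities on $\cX$.
\begin{enumerate}
\item[(a)] Some $\varphi\in\Phi$ satisfies $P\varphi+Q(1/\varphi)-2\le-h^2(P,Q)/2$.
\item[(b)] Every $\varphi\in\Phi$ satisfies $P\sqrt\varphi\le1+(Q\varphi-1)/2+5h^2(P,Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a^2$ and $b^2$, with $a,b\ge0$, be the densities of $P$ and $Q$ with respect to a common measure.

For (a), let $\psi=(b-a)/(b+a)$, with $\psi=0$ when $a=b=0$. This is the bounded test function used by Baraud and Romon (2026). For $\varphi=1+\psi/2$, a direct computation gives
\[
a^2(1-\varphi)+b^2\Big(1-\frac1\varphi\Big)=\frac{(b-a)^2}{4}\cdot\frac{8-(1-\psi)^2}{4+2\psi}\ge\frac{(b-a)^2}4,
\]
and it remains to integrate.

For (b), let $v=\sqrt\varphi-1\le1/2$. Then
\[
v(a^2-b^2)=v(a-b)^2+2vb(a-b)\le\tfrac12v^2b^2+\tfrac52(a-b)^2.
\]
We integrate and use $v+v^2/2=(\varphi-1)/2$.
\end{proof}

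\subsection{Proof of Proposition~\ref{prop-test}}
Let $U$ be the set of triples $\tau=(w,M,(\varphi_{f,\sigma}))$ where $(w,M)$ satisfies (i) and each $\varphi_{f,\sigma}$ belongs to $\Phi$. The constraint (i) is linear, so $U$ is convex and weakly compact. For $\tau\in U$, write $g_f=f-Mf$ and define
\begin{align*}
c_{f,\sigma}(\tau)&=\sup_{\theta\in\Theta}\Big[\frac{\sigma g_f(\theta)}\lambda+\frac{P_\theta\varphi_{f,\sigma}-1}2\Big],\\
G_\tau(y)&=\sum_fq(f)\,\frac{\exp[c_{f,+}(\tau)+c_{f,-}(\tau)]}{\sqrt{\varphi_{f,+}(y)\varphi_{f,-}(y)}}.
\end{align*}
The function $c_{f,\sigma}$ is finite since $\Theta$ is bounded. It is convex and lower semicontinuous as a supremum of continuous affine functions. Each term of $G_\tau(y)$ is a nonnegative multiple of the exponential of a convex function of $\tau$. Hence, for every probability $Q\ll\mu$, the map $\tau\mapsto QG_\tau$ is convex and lower semicontinuous, for the norm and therefore for the weak topology.

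\emph{Step 1: a kernel adapted to a given $Q$.} Fix $Q\ll\mu$ and choose $\theta_0\in\Theta$ with $h^2(P_{\theta_0},Q)\le\inf_\theta h^2(P_\theta,Q)+x/2$. By the triangle inequality,
\begin{equation}\label{eq-proj}
h^2(\theta,\theta_0)\le4h^2(P_\theta,Q)+x\quad\text{for all }\theta\in\Theta.
\end{equation}
Cover $\sB=\sB(\theta_0,x)$ with balls of radius $r$ centred at $b_1,\dots,b_N$. For each pair $(i,j)$, pick a form in $\cD$ whose value at $b_i-b_j$ is $\norm{b_i-b_j}_\cD$. Let $\cD_0$ be the set of these forms and $w$ the uniform distribution on $\cD_0$. Since $\cD_0$ has at most $N^2$ elements, every kernel supported by $\cD_0$ satisfies (i).

Let $f\in\cD$ and $\theta,\theta'\in\sB$. If $b_i$ and $b_j$ are within $r$ of $\theta$ and $\theta'$, the corresponding form $f'\in\cD_0$ satisfies
\[
f'(\theta-\theta')\ge\norm{b_i-b_j}_\cD-2r\ge f(\theta-\theta')-4r.
\]
We apply Lemma~\ref{lem-fan} to the probabilities on $\cD_0$ and the convex set $\sB\times\sB$. It provides a probability $M(f,\cdot)$ on $\cD_0$ such that $g_f(\theta-\theta')\le4r$ simultaneously for all $\theta,\theta'\in\sB$.

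If $\theta\notin\sB$, the point $\theta_0+s(\theta-\theta_0)$ with $s=x/h^2(\theta,\theta_0)$ belongs to $\sB$ by \eqref{eq-shrink}. With \eqref{eq-proj}, we deduce that for every $\theta\in\Theta$,
\begin{equation}\label{eq-osc}
\frac{|g_f(\theta-\theta_0)|}{\lambda}\le\frac{4r}\lambda\max\Big\{1,\frac{h^2(\theta,\theta_0)}x\Big\}\le\frac x{16}+\frac{h^2(P_\theta,Q)}4.
\end{equation}

\emph{Step 2: tests adapted to $Q$.} For given $f$ and $\sigma$, consider
\[
F(\varphi,\theta)=\frac{\sigma g_f(\theta)}\lambda+\frac{P_\theta\varphi+Q(1/\varphi)-2}2.
\]
This function is convex in $\varphi$ and affine in $\theta$. By Lemma~\ref{lem-phi}(a) and \eqref{eq-osc}, $\min_\varphi F(\varphi,\theta)\le\sigma g_f(\theta_0)/\lambda+x/16$ for every $\theta$. Lemma~\ref{lem-fan} then gives functions $\varphi_{f,\sigma}$, and hence a triple $\tau$, such that
\[
c_{f,\sigma}(\tau)+\frac{Q(1/\varphi_{f,\sigma})-1}2\le\frac{\sigma g_f(\theta_0)}\lambda+\frac x{16}.
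\]
The terms in $g_f(\theta_0)$ cancel when we sum over $\sigma$. Moreover,
\[
Q\Big(\frac1{\sqrt{\varphi_{f,+}\varphi_{f,-}}}\Big)\le\frac12\sum_\sigma Q(1/\varphi_{f,\sigma})\le\exp\Big[\sum_\sigma\frac{Q(1/\varphi_{f,\sigma})-1}2\Big].
\]
Therefore $QG_\tau\le e^{x/8}$.

\emph{Step 3: removing $Q$.} We have shown that $\sup_{Q\ll\mu}\min_{\tau\in U}QG_\tau\le e^{x/8}$. By Lemma~\ref{lem-fan}, a single $\tau$ satisfies $QG_\tau\le e^{x/8}$ for all $Q\ll\mu$. This means that $G_\tau\le e^{x/8}$ $\mu$-almost everywhere. On the exceptional set we give all the $\varphi_{f,\sigma}$ the value $3/2$. This leaves the $c_{f,\sigma}$ unchanged and gives $G_\tau$ its smallest possible value there, so the inequality now holds everywhere.

The functions $u_{f,\sigma}=c_{f,\sigma}(\tau)-\frac12\log\varphi_{f,\sigma}$ thus satisfy (iii) with $x/8$ in place of $x/4$. By the definition of $c_{f,\sigma}$ and Lemma~\ref{lem-phi}(b),
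\[
\int e^{t(y,\theta,f,\sigma)}dP(y)\le\exp\Big[\frac{1-P_\theta\varphi_{f,\sigma}}2\Big]\,P\sqrt{\varphi_{f,\sigma}}\le\exp[5h^2(P,P_\theta)],
\]
which is (ii). Finally, we round the bounded functions $u_{f,\sigma}$ up to multiples of $x/16$. They then take finitely many values, (ii) is preserved and (iii) holds.\qed

\subsection{End of the proof of Theorem~\ref{thm-main}}
We first show that $\gT$ cannot be small at two distant points.

\begin{prop}\label{prop-path}
Whatever the values of $X_1,\dots,X_n$, for all $\theta,\theta'\in\Theta$,
\[
\norm{\theta-\theta'}\le\gT(\theta)+\gT(\theta')+400\,\overline r.
\]
\end{prop}

\begin{proof}
Let $M^{(k)}=n_k^{-1}\sum_{i\in I_k}M_i$ and $Z_k(f)=\sum_{i\in I_k}(u_{i,f,+}+u_{i,f,-})(X_i)$. By \eqref{eq-q} and (iii),
\begin{equation}\label{eq-Z}
\sum_f\pi_{k-1}(f)e^{Z_k(f)}=\prod_{i\in I_k}\sum_fq_i(f)e^{(u_{i,f,+}+u_{i,f,-})(X_i)}\le e^{n_kx_k/4}.
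\end{equation}
By the definitions of $t_i$ and $\beta_k$, for every $f\in\cD$,
\begin{equation}\label{eq-id}
\frac{(f-M^{(k)}f)(\theta-\theta')}{\beta_k}=\sum_{i\in I_k}t_i(X_i,\theta,f,+)+\sum_{i\in I_k}t_i(X_i,\theta',f,-)+Z_k(f).
\end{equation}

Choose $f_0\in\cD$ with $f_0(\theta-\theta')=\norm{\theta-\theta'}_\cD$. Let $\rho_0$ be the Dirac mass at $f_0$, let $\rho_k=\rho_{k-1}M^{(k)}$, and write $\overline\rho_k=\sum_f\rho_k(f)f$. We have $\rho_k\le N_k^2\pi_k$ for $0\le k\le S$. For $k=0$ this holds because $\pi_0$ is uniform, and for $k\ge1$ it follows from (i). By Jensen's inequality, every function $\Psi$ on $\cD$ therefore satisfies
\[
\rho_{k-1}\Psi\le\log\big(\rho_{k-1}e^\Psi\big)\le2\log N_{k-1}+\log\big(\pi_{k-1}e^\Psi\big).
\]
We integrate \eqref{eq-id} with respect to $\rho_{k-1}$ and apply this inequality to each of the three terms on the right. With \eqref{eq-Z}, we get
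\begin{align*}
(\overline\rho_{k-1}-\overline\rho_k)(\theta-\theta')&\le\beta_k\Big[\gT_{k,+}(\theta)+\gT_{k,-}(\theta')+\frac{n_kx_k}4+6\log N_{k-1}\Big]\\
&\le\beta_k\big[\gT_{k,+}(\theta)+\gT_{k,-}(\theta')\big]+400r_k,
\end{align*}
since $\log N_{k-1}\le n_kx_k$. As $N_S=1$, we have $\rho_S=\pi_S$, so the form $\overline\rho_S$ does not depend on $(\theta,\theta')$. Summing over $k$ gives
\[
\norm{\theta-\theta'}_\cD-\overline\rho_S(\theta-\theta')\le\sum_{k=1}^S\beta_k\big[\gT_{k,+}(\theta)+\gT_{k,-}(\theta')\big]+400\sum_{k=1}^Sr_k.
\]
We average this inequality with the one obtained by exchanging $\theta$ and $\theta'$. The terms in $\overline\rho_S$ cancel, and we conclude with \eqref{eq-D}.
\end{proof}

Now fix $\theta\in\Theta$. The prior $\pi_{k-1}$ depends on the earlier blocks only, and $t_i$ is chosen from $X_1,\dots,X_{i-1}$. Conditioning successively and using (ii), we obtain $\E\, e^{\gT_{k,\sigma}(\theta)}\le e^{5\Delta(\theta)}$ for all $k$ and $\sigma$.

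Let $\beta=\sum_k\beta_k\le64\overline r/\xi$. The variable $\gT(\theta)/\beta$ is a convex combination of the $\gT_{k,\sigma}(\theta)$, whence $\E\, e^{\gT(\theta)/\beta}\le e^{5\Delta(\theta)}$. By Markov's inequality, $\gT(\theta)\le\beta[z+5\Delta(\theta)]$ with probability at least $1-e^{-z}$. Proposition~\ref{prop-path} and \eqref{eq-min} give $\norm{\widehat\theta-\theta}\le2\gT(\theta)+401\overline r$, and \eqref{eq-main} follows.\qed

\section{Other proofs}\label{s-pf2}
We use Fano's inequality in the following form. Consider $N\ge2$ distributions whose average divergence from some fixed distribution is at most $I$. The average error probability $\alpha$ of any test between them satisfies
\[
-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)+\alpha\log(N-1)\ge\log N-I.
\]
In particular $\alpha\ge1-(I+\log2)/\log N$. If $I\le(\log N)/8$, it also gives $\alpha\ge1/4$. In that case, if the parameters are $r$-separated, the maximal expected loss of every estimator is at least $r/8$.

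\subsection{Proof of Proposition~\ref{prop-low}}
If $h^2(\theta,\theta')\le\xi/(10n)\le1/10$, one of the two error probabilities of any test between $\theta$ and $\theta'$ is at least
\[
\tfrac14\big(1-h^2(\theta,\theta')\big)^{2n}\ge\tfrac14e^{-\xi/4}>e^{-\xi}.
\]
Hence $R_n(\xi)\ge\omega(\xi/(10n))/2\ge\omega(\xi/n)/20$.

Let $r<\ff(4\kappa n)$ and consider $N$ corresponding points. If $\log N<4$, they lie in some $\sB(\theta_0,1/n)$, so that $r\le2\omega(1/n)\le40R_n(\xi)$. Otherwise, by Assumption~\ref{ass}, Fano's inequality applies with $I=(\log N)/4+1$. It gives $\alpha>1/4>e^{-\xi}$, hence $R_n(\xi)\ge r/2$. We conclude with \eqref{eq-scale}.\qed

\subsection{Proof of Theorem~\ref{thm-fano}}
Let $b=H^{1/S}$. If $n<4S$, then by \eqref{eq-scale} and \eqref{eq-ef} the diameter of $\Theta$ satisfies $\omega(1)\le\ff(\log2)\le6\,\ff(n/(Sb))$, and any estimator suits. We therefore assume that $n\ge4S$. The $r_k$ can be taken arbitrarily close to the entropy numbers, so it suffices to bound the sum of the latter.

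We apply Theorem~\ref{thm-main} with $S+1$ blocks. We take
\[
N_k=\lfloor\exp(\xi b^{S-k})\rfloor\quad(0\le k\le S),\qquad N_{S+1}=1,
\]
with $n_k=\lfloor n/(4S)\rfloor$ for $k\le S$ and $n_{S+1}=\lfloor n/4\rfloor$. Then $\ee(1,N_0)\le\varepsilon$. For $1\le k\le S$, we have $x_k\le16S\xi b^{S-k+1}/n$ and $\log(N_k+1)\ge\xi b^{S-k}$. By \eqref{eq-ef} and \eqref{eq-scale},
\[
\ee(x_k,N_k)\le\ff\Big(\frac n{16Sb}\Big)\le16\,\ff\Big(\frac n{Sb}\Big).
\]
Finally $x_{S+1}\le16\xi/n$, so $\ee(x_{S+1},1)\le16\,\omega(\xi/n)$. This proves the first claim.

In dimension $d$, a subset of a ball of radius $R$ can be covered by $(1+2R/r)^d$ balls of radius $r$ centred in this subset. Hence
\begin{equation}\label{eq-vol}
\ee(x,\lfloor e^y\rfloor)\le4\,\omega(x)e^{-y/d}\quad\text{for }y\ge d.
\end{equation}
Let $H=2d\log(ed)$. The blocks above use at most $n/2$ observations. We place $J$ further blocks before them, where $2^{J+1}\le n<2^{J+2}$. They are labelled $j=J,\dots,1$ in this order. Block $j$ has size $\lfloor n2^{-j-1}\rfloor$ and brings the cardinality down from $\lfloor\exp(2^j\xi H)\rfloor$ to $\lfloor\exp(2^{j-1}\xi H)\rfloor$. Its value of $x$ is at most $8\cdot4^j\xi H/n$. By \eqref{eq-vol} and \eqref{eq-scale}, these blocks contribute at most
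\[
32\,\omega(\xi/n)\sum_{j\ge1}4^jH(ed)^{-2^j}\le C\omega(\xi/n).
\]
The initial term is now at most $4\omega(1)e^{-n/2}\le4ne^{-n/2}\omega(1/n)\le C\omega(\xi/n)$.\qed

\subsection{Proof of Proposition~\ref{prop-ex}}
Draw $\theta$ uniformly in $\{-1/2,1/2\}^d$. Each index $j$ is absent from the sample with probability at least $1-n/d=1/2$. In that case the conditional expectation of $|\widehat\theta_j-\theta_j|$ is at least $1/2$. The expected loss is therefore at least $\ell/4$. The loss never exceeds $\ell$, so it is larger than $\ell/10$ with probability at least $3/20>e^{-2}$.

Given an integer $k_0\ge0$, cut the range of each coordinate $j\in A_k$ with $k\le k_0$ into $2^{k_0-k}$ equal intervals. The logarithm of the number of resulting cells is at most
\[
\sum_{k\le k_0}4^k(k_0-k)\log2<4^{k_0}/2.
\]
Within a cell, the levels $k\le k_0$ contribute at most $2$ to the distance. The choice $k_0=\ell$ proves the covering claim.

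A direct computation gives $h^2(\theta,\theta')\ge|\theta-\theta'|^2/(12d)$. Consider $N\ge2$ points in $\sB(\theta_0,m(\log N)/n)$ and define $k_0\ge0$ by $4^{k_0}\le2\log N<4^{k_0+1}$. There are fewer than $N$ cells, so two of the points, $\theta$ and $\theta'$, share a cell. Moreover
\[
|\theta-\theta'|\le2\sqrt{24m\log N}\le14\sqrt m\,2^{k_0}.
\]
By the Cauchy--Schwarz inequality, level $k$ contributes at most $\min\{1,2^{-k}|\theta-\theta'|\}$ to $\norm{\theta-\theta'}$. Hence
\[
\norm{\theta-\theta'}\le2+\sum_{i\ge1}\min\{1,14\sqrt m\,2^{-i}\}\le8+\tfrac12\log_2m,
\]
which gives the bound on $\ff(n/m)$.\qed

\subsection{Proof of Theorem~\ref{thm-hilbert}}
In the definition of $\ff_{\KL}$, the best $Q$ is the distribution associated with the barycentre of the $\theta_i$. Shrinking the points towards this barycentre and using the convexity of $\KL$, we get $\ff_{\KL}(t/m)\le m\,\ff_{\KL}(t)$ for $m\ge1$. This proves the last inequality. Fano's inequality shows that the risk is at least $\ff_{\KL}(8n)/8\ge\ff_{\KL}(n)/64$.

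We turn to the middle inequality. The diameter of $\Theta$ is at most $\ff_{\KL}(1)$, so we may assume that $n\ge S+1$. The randomised rules with values in a fixed finite $\varepsilon$-net form a weakly compact convex set. By Lemma~\ref{lem-fan} it suffices, up to an additional error $\varepsilon$, to bound the Bayes risk when the parameter $\vartheta$ has a finitely supported prior. We use a Bayesian form of the halving scheme. The compression of the parameter is in the spirit of Dong and Van Roy (2018).

Let $m=\lfloor n/(S+1)\rfloor\ge n/(4S)$, let $r>\ff_{\KL}(m/4)$, and write $X^\tau=(X_1,\dots,X_\tau)$. Set $H_0=H$ and $H_{k+1}=2+H_k/2$. For $0\le k\le S$ we build an integer $\tau_k\le km$ and a finitely valued function $J_k$ of $(\vartheta,X^{\tau_k})$ such that the conditional entropy of $J_k$ given $X^{\tau_k}$ is at most $H_k$ and
\begin{equation}\label{eq-ind}
\E\,\big\|\vartheta-\E[\vartheta\mid J_k,X^{\tau_k}]\big\|^2\le\varepsilon^2+kr^2.
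\end{equation}
We start with $\tau_0=0$ and let $J_0$ be the index of a ball of the covering that contains $\vartheta$.

Given $J_k$, the chain rule provides an integer $\tau\in[\tau_k,\tau_k+m)$ such that the mutual information between $J_k$ and $X_{\tau+1}$ given $X^\tau$ is at most $H_k/m$. Let $\overline\theta=\E[\vartheta\mid J_k,X^\tau]$ and $\widetilde\theta=\E[\vartheta\mid X^\tau]$. Both belong to $\Theta$. As the model is affine, the bound on the information reads
\begin{equation}\label{eq-info}
\E\,\KL(P_{\overline\theta},P_{\widetilde\theta})\le H_k/m.
\end{equation}
Given $X^\tau$, the variable $\overline\theta$ takes finitely many values. Call the level of such a value $\theta$ the least integer $j\ge1$ with $m\,\KL(P_\theta,P_{\widetilde\theta})\le4j$. Within each level, select greedily a maximal $r$-separated set of representatives. Since $r>\ff_{\KL}(m/4)$, there are at most $e^j$ of them at level $j$.

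Set $\tau_{k+1}=\tau$ and let $J_{k+1}$ be the index of the first representative that has the level of $\overline\theta$ and lies within $r$ of it. The weights $(2e)^{-j}$ of the representatives add up to at most one. The conditional entropy of $J_{k+1}$ is therefore at most twice the expected level, hence at most $2+H_k/2$ by \eqref{eq-info}. Conditioning on $X^\tau$ instead of $X^{\tau_k}$ cannot increase the left-hand side of \eqref{eq-ind}. By Pythagoras' theorem, replacing $J_k$ by $J_{k+1}$ then increases it by at most $r^2$. This completes the induction.

We have $H_S\le5$. Define $\tau$, $\overline\theta$ and $\widetilde\theta$ once more, with $k=S$. By the case $N=2$ of the definition of $\ff_{\KL}$, the inequality $m\,\KL(P_\theta,P_{\widetilde\theta})\le1$ implies $\norm{\theta-\widetilde\theta}\le r$. Shrinking $\overline\theta$ towards $\widetilde\theta$, we deduce that $\norm{\overline\theta-\widetilde\theta}\le r[1+m\,\KL(P_{\overline\theta},P_{\widetilde\theta})]$. With \eqref{eq-ind} and \eqref{eq-info},
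\[
\E\norm{\vartheta-\widetilde\theta}\le\sqrt{\varepsilon^2+Sr^2}+6r.
\]
Since $\widetilde\theta$ is an estimator and $\ff_{\KL}(m/4)\le16\,\ff_{\KL}(n/S)$, the result follows.\qed

\subsection{Proof of Corollary~\ref{cor-gauss}}
For the lower bound, shrink a configuration from the definition of $\ff_A$ towards $\theta_0$ by a factor $2$. The divergences from the distribution at $\theta_0$ become at most $(\log N)/8$, and Fano's inequality applies.

For the upper bound, consider the affine model
\[
P_\theta(j,s)=\frac{1+s\sqrt{p/n}\,(A\theta)_j}{2p}\quad\text{on }\{1,\dots,p\}\times\{-1,1\}.
\]
For $n$ large the numerators lie in $[1/2,3/2]$, and $h^2(\theta,\theta')\ge|A(\theta-\theta')|^2/(12n)$. By shrinking, $\ff(n/m)\le\sqrt{12m}\,\ff_A$ for $m\ge1$, and $\omega(1/n)\le C\ff_A$ by \eqref{eq-ef}. We apply the second part of Theorem~\ref{thm-fano} with $\xi=1$ and $S=\lceil\log(ed)\rceil$, for which $H^{1/S}\le C$. Integrating in $z$, we see that the minimax expected loss in this model is at most $C\log^{3/2}(ed)\ff_A$ for all large $n$.

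Fix a finite $\eta$-net $\mathcal N$ of $\Theta$ and a finitely supported prior $\nu$. If an experiment has likelihood ratios $\Lambda_\theta$ with respect to a reference probability, its Bayes risk among $\mathcal N$-valued rules is the expectation, under this reference, of
\[
\min_{a\in\mathcal N}\sum_\theta\nu(\theta)\Lambda_\theta\norm{a-\theta}.
\]
Take the uniform distribution as the reference in the model above. By the central limit theorem, the likelihood ratios of the $n$-sample converge jointly in distribution to $\exp(\langle A\theta,W\rangle-|A\theta|^2/2)$. They are uniformly integrable, since they and their limits are nonnegative with mean one. The Bayes risks therefore converge to that of the Gaussian experiment, which is consequently at most $C\log^{3/2}(ed)\ff_A+\eta$. We take the supremum over $\nu$, apply Lemma~\ref{lem-fan} as in the previous proof, and let $\eta$ tend to zero.\qed

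\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt

Audibert, J.-Y. and Bousquet, O. (2007). Combining PAC-Bayesian and generic chaining bounds. \emph{J. Mach. Learn. Res.} 8.

Baraud, Y. (2021). Tests and estimation strategies associated to some loss functions. \emph{Probab. Theory Related Fields} 180.

Baraud, Y. and Romon, G. (2026). Statistical inference via T-posterior randomised estimators. arXiv preprint.

Bickel, P. and Ritov, Y. (1988). Estimating integrated squared density derivatives: sharp best order of convergence estimates. \emph{Sankhy\=a Ser. A} 50.

Birg\'e, L. (1983). Approximation dans les espaces m\'etriques et th\'eorie de l'estimation. \emph{Z. Wahrsch. Verw. Gebiete} 65.

Birg\'e, L. and Massart, P. (1998). Minimum contrast estimators on sieves: exponential bounds and rates of convergence. \emph{Bernoulli} 4.

Catoni, O. (2004). \emph{Statistical Learning Theory and Stochastic Optimization}. Springer.

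Chen, F., Foster, D., Han, Y., Qian, J., Rakhlin, A. and Xu, Y. (2024). Assouad, Fano, and Le Cam with interaction: a unifying lower bound framework and characterization for bandit learnability. \emph{NeurIPS}.

Chen, J. and Wu, Y. (2026). Sharp regret--Hellinger bounds for Gaussian empirical Bayes via polynomial approximation. arXiv:2605.02070.

Compton, S., Lugosi, G., Mourtada, J., Qian, J. and Zhivotovskiy, N. (2026). Ratio covers of convex sets and optimal mixture density estimation. arXiv:2602.16142.

Dong, S. and Van Roy, B. (2018). An information-theoretic analysis for Thompson sampling with many actions. \emph{NeurIPS}.

Donoho, D. (1994). Statistical estimation and optimal recovery. \emph{Ann. Statist.} 22.

Donoho, D. and Liu, R. (1991). Geometrizing rates of convergence, II. \emph{Ann. Statist.} 19.

Fan, K. (1953). Minimax theorems. \emph{Proc. Nat. Acad. Sci. U.S.A.} 39.

Jia, Z., Polyanskiy, Y. and Wu, Y. (2023). Entropic characterization of optimal rates for learning Gaussian mixtures. \emph{COLT}.

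Juditsky, A. and Nemirovski, A. (2009). Nonparametric estimation by convex programming. \emph{Ann. Statist.} 37.

Juditsky, A. and Nemirovski, A. (2020). \emph{Statistical Inference via Convex Optimization}. Princeton University Press.

Jung, J. and Gao, C. (2026). Sharp inequalities between total variation and Hellinger distances for Gaussian mixtures. arXiv:2602.03202.

Lattimore, T. and Szepesv\'ari, C. (2020). Exploration by optimisation in partial monitoring. \emph{COLT}.

Le Cam, L. (1973). Convergence of estimates under dimensionality restrictions. \emph{Ann. Statist.} 1.

Neykov, M. (2023). On the minimax rate of the Gaussian sequence model under bounded convex constraints. \emph{IEEE Trans. Inform. Theory} 69.

Polyanskiy, Y. and Wu, Y. (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.

Shrotriya, S. and Neykov, M. (2022). Revisiting Le Cam's equation: exact minimax rates over convex density classes. arXiv:2210.11436.

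Vovk, V., Takemura, A. and Shafer, G. (2005). Defensive forecasting. \emph{AISTATS}.

Yang, Y. and Barron, A. (1999). Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.} 27.

\endgroup
\end{document}
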